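# The Jensen–Varadhan large deviation principle for stochastic conservation laws and the asymmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jensen and Varadhan proposed that large deviations from a hyperbolic hydrodynamic limit are governed by the positive part of the entropy production. The lower bound with this rate function has been known only near special weak solutions. We prove the full principle on the circle for quasilinear parabolic SPDEs with vanishing viscosity and conservative noise, including nonconvex fluxes. We also prove it for the asymmetric simple exclusion process with any asymmetry. Along the way we prove the periodic form of the Γ-convergence conjecture of Bellettini, Bertini, Mariani and Novaga. We also show that, for a strictly convex flux, finite production of one uniformly convex entropy implies finite production of all smooth entropies.

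## 1. Introduction

Dong, Zhang and Zhang [DZZ] proved the Freidlin–Wentzell large deviation principle (LDP) for quasilinear convection–diffusion SPDEs at fixed viscosity. Their proof rests on uniqueness for the skeleton equation. We study the regime in which the viscosity vanishes together with a conservative noise. The limit equation is

$$u_t+f(u)_x=0. \tag{1.1}$$

It has many weak solutions, and the problem is to find the probability of each. For particle systems, Kipnis and Landim [KL, Ch. 8] list this among the main open questions on hydrodynamic limits.

### 1.1 Setting

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\Omega=(0,T)\times\mathbb T$. Throughout, $f\in C^2[0,1]$ is affine on no interval. Let $U$ be the space of measurable maps $\mathbb T\to[0,1]$ with the $H^{-1}$ metric, and fix $u_0\in U$. Let $\mathcal X$ be $C([0,T];U)$ with the metric

$$d(u,w)=\|u-w\|_{L^1(\Omega)}+\sup_t\|u(t)-w(t)\|_{H^{-1}}.$$

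A *weak solution* is a $u\in\mathcal X$ solving (1.1) in distributions. An *entropy* is a function $\eta\in C^2[0,1]$, or a convex $\eta\in C[0,1]\cap C^2(0,1)$. With $q'=\eta'f'$, put

$$\mu_\eta=\eta(u)_t+q(u)_x,\qquad \|\mu_\eta^+\|=\sup\{\mu_\eta(\varphi):\varphi\in C_c^\infty(\Omega),\ 0\le\varphi\le1\}.$$

A *kinetic measure* for $u$ is a finite signed measure $\rho$ on $[0,1]\times\Omega$ such that $\mu_\eta=\int\eta''(v)\rho(dv,\cdot)$ for all $\eta\in C^2[0,1]$. It is unique if it exists.

Let $D>0$ be Lipschitz on $[0,1]$. Let $a\in C^2[0,1]$ be positive on $(0,1)$, with $a(0)=a(1)=0$. Following Mariani [Ma], consider

$$du=\Big[-f(u)_x+\frac\varepsilon2(D(u)u_x)_x\Big]dt+\varepsilon^\gamma\big(a(u)\,j^\varepsilon*d\mathcal W\big)_x,\qquad u(0)=u_0. \tag{1.2}$$

Here $\mathcal W$ is a cylindrical Brownian motion on $L^2(\mathbb T)$, and the $j^\varepsilon\in H^1(\mathbb T)$ are probability densities. We assume

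$$\kappa_\varepsilon:=\varepsilon^{2\gamma-2}\big(\|j^\varepsilon\|_2^2+\varepsilon\|j^\varepsilon_x\|_2^2\big)\to0,\qquad \int_{-1/2}^{1/2}|x|\,j^\varepsilon(x)\,dx=o(\varepsilon). \tag{1.3}$$

The first condition is Mariani's, and it forces $\gamma>1$. Under it, (1.2) has a unique strong solution $u^\varepsilon\in\mathcal X\cap L^2(0,T;H^1)$ for small $\varepsilon$ [Ma]. The second condition says that the correlation length is small compared with the width of a viscous shock.

Define

$$H(u)=\int\frac{D(v)}{a(v)^2}\,\rho^+(dv,dt,dx)$$

if $u$ is a weak solution with $u(0)=u_0$ and kinetic measure $\rho$. Put $H(u)=\infty$ otherwise.

### 1.2 Results

**Theorem A.** *Under (1.3), $u^\varepsilon$ satisfies the LDP in $\mathcal X$ with speed $\varepsilon^{1-2\gamma}$ and good rate function $H$.*

For $\psi\in L^2(\Omega)$, let $w^{\varepsilon,\psi}$ solve the skeleton equation

$$w_t+\big(f(w)+a(w)\psi\big)_x=\frac\varepsilon2(D(w)w_x)_x,\qquad w(0)=u_0. \tag{1.4}$$

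Put $\mathcal C_\varepsilon(\psi)=\frac1{2\varepsilon}\int_\Omega\psi^2$ and $H_\varepsilon(w)=\inf\{\mathcal C_\varepsilon(\psi):w=w^{\varepsilon,\psi}\}$. This is the functional of [BBMN], on the circle and with conductivity $a^2$.

**Theorem B.** *$H_\varepsilon$ Γ-converges to $H$ on all of $\mathcal X$.*

In the asymmetric simple exclusion process (ASEP) $\xi_t$ on $\mathbb Z/N\mathbb Z$, particles jump right at rate $p$ and left at rate $1-p$. Jumps to occupied sites are suppressed. Put $u^N(t,x)=\xi_{Nt}(\lceil Nx\rceil)$.

**Theorem C.** *Let $\frac12<p\le1$, $f(v)=(2p-1)v(1-v)$ and $\eta(v)=v\log v+(1-v)\log(1-v)$. Suppose the initial configurations are deterministic and $u^N(0)\to u_0$ in $U$. Then $u^N$ satisfies the LDP in the Skorokhod space $\mathbb D([0,T];U)$ with speed $N$ and good rate function*

$$I_{JV}(u)=\begin{cases}\|\mu_\eta^+\|&\text{if $u$ is a weak solution with }u(0)=u_0,\\ \infty&\text{otherwise.}\end{cases}$$

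**Theorem D.** *Let $f$ be strictly convex or strictly concave, and let $\eta$ be an entropy with $\inf\eta''>0$. If a weak solution has $\|\mu_\eta^+\|<\infty$, then it has a kinetic measure $\rho$. This measure is concentrated over a countably rectifiable subset of $\Omega$, and $\|\mu_\eta^+\|=\int\eta''\,d\rho^+$.*

### 1.3 Previous results

- For $p=1$, Jensen [Je] and Varadhan [Va] proved the upper bound of Theorem C, and the lower bound near special solutions. Vilensky [Vi] enlarged that class.
- Quastel and Tsai [QT] proved a full LDP for $p=1$ on the line, using determinantal formulas. Their rate function is the relaxation of $I_{JV}$ from a class of elementary solutions. For $p<1$, one-point upper tails are known [DZ], but to my knowledge no path-level LDP was.
- Mariani [Ma] proved the upper bound in Theorem A. Bellettini, Bertini, Mariani and Novaga [BBMN] proved, on the line, equicoercivity and the Γ-liminf inequality. Both papers obtain the matching bound only for "entropy-splittable" solutions, and leave the general case open.
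- De Lellis, Otto and Westdickenberg [DOW1] constructed the jump set of solutions with a kinetic measure. Concentration of $\rho$ on this set was proved by Marconi [Mc] for Burgers' equation, and by Ancona, Marconi and Talamini [AMT] for nonconvex fluxes. Lamy and Otto [LO] obtained partial regularity from a single entropy.

What is new is the lower bound for every weak solution in Theorems A and C, the Γ-limsup inequality, the upper bound for $p<1$, and the passage from one entropy to all in Theorem D. We treat only one periodic space dimension.

### 1.4 Method

We work with the height function $h$, where $h_x=u$. Both the skeleton equation and ASEP contract heights in the supremum norm. So it suffices to follow $h$ on each of many short time strips, restarting from $h$ on each strip, provided the errors have a small sum. We never need to approximate $u$ by regular weak solutions.

The key estimate is Lemma 3.1. It says that jumps smaller than $\delta$, however numerous, move $h$ away from the viscosity solution at speed only $O(\delta)$. Thus only finitely many jumps need to be forced on each strip.

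### 1.5 Standard facts

Put $V=1+\max|f'|$.

**(F1)** Let $S_t$ be the viscosity semigroup of $g_t+f(g_x)=0$, acting on functions with slopes in $[0,1]$. Then $(S_tg)_x$ is the Kruzhkov solution [KR]. Also, $S_tg$ is the uniform limit of the solutions with $\frac\varepsilon2D(g_x)g_{xx}$ on the right side. Two viscosity solutions satisfy the local estimate

$$|g_1-g_2|(t,x)\le\max_{|y-x|\le Vr}|g_1-g_2|(t-r,y).$$

**(F2)** Let $\nu$ be a finite measure on $\Omega$. The set where $\limsup_{r\to0}\nu(B_r(z))/r\ge c>0$ has finite length $\mathcal H^1$. If $\nu(A)=0$, then $\nu(B_r(z))=o(r)$ for $\mathcal H^1$-a.e. $z\in A$. See [AFP, Thm 2.56].

**(F3)** A planar Borel set of σ-finite length is the union of a set covered by countably many $C^1$ arcs and a purely unrectifiable set. By Besicovitch's theorem, almost every projection of the latter is Lebesgue null. See [Mt, Ch. 15 and 18].

**(F4)** Relative entropy satisfies $Q(A)\log(1/P(A))\le\mathrm{Ent}(Q|P)+\log2$.

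## 2. Tame heights

A *height* is a Lipschitz function $h$ on $[0,T]\times\mathbb R$ such that $0\le h_x\le1$ and $h(t,x+1)-h(t,x)$ is constant. Put $X(v)=(-f(v),v)$. Every weak solution has a height with $\nabla h=X(u)$ and $h(0,0)=0$.

Write $h^{z,r}(y)=(h(z+ry)-h(z))/r$. A *blow-up* at $z$ is a locally uniform limit of $h^{z,r}$ along some sequence $r\to0$.

The linear solutions are $\ell_v(t,x)=vx-f(v)t$. For $\alpha\ne\beta$, let $s=(f(\beta)-f(\alpha))/(\beta-\alpha)$. The *wedge* $W_{\alpha\beta}$ equals $\ell_\alpha$ for $x\le st$ and $\ell_\beta$ for $x\ge st$. For $v$ between $\alpha$ and $\beta$, put

$$\rho_{\alpha\beta}(v)=\operatorname{sgn}(\alpha-\beta)\big(f(v)-f(\alpha)-s(v-\alpha)\big),$$

and put $\rho_{\alpha\beta}(v)=0$ elsewhere. Integration by parts shows that the wedge produces the entropy $\eta$ at rate $\int\eta''\rho_{\alpha\beta}\,dv$ per unit time.

Call $g$ *reversible* in an open set if $\phi_t+f(\phi_x)=0$ at every local extremum of $g-\phi$ there, for every $\phi\in C^1$. Equivalently, $g$ is a viscosity solution in both time directions.

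**Definition.** A height $h$ is *tame* if there is a finite measure $\nu$ on $\Omega$ with the following property. Whenever $B_{r_n}(z_n)\subset\Omega$, $r_n\to0$ and $\nu(B_{r_n}(z_n))=o(r_n)$, every uniform limit point of $h^{z_n,r_n}$ is reversible in $B_1$.

This definition does not mention entropies, which will let us verify it directly for ASEP. The blow-up strategy below follows [DOW1].

**Lemma 2.1.** *Let $g$ be Lipschitz, with $0\le g_x\le1$. Suppose that $g$ is reversible in the plane, or that it is reversible in a half-plane and affine on its boundary. Then $g=\ell_v+\text{const}$ there, for some $v$.*

*Proof.* By (F1), $u=g_x$ is locally a Kruzhkov solution in both time directions. So the entropy inequalities for $(u-k)^+$ are equalities. Differentiating from the right in $k$ gives

$$(\partial_t+f'(k)\partial_x)1_{\{u>k\}}=0. \tag{2.1}$$

In the plane, suppose $u$ is not constant. Choose $k<k'$ strictly between its essential bounds, with $f'(k)\ne f'(k')$. Then $\{u\le k\}$ and $\{u>k'\}$ are non-null unions of lines in two different directions. They meet in a non-null set, which is impossible.

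For the half-plane, take orthonormal coordinates in which it is $\{y_2>0\}$, and write $X=(F,G)$ in these coordinates. Then $g_{y_1}=F(u)$. The function $F$ is constant on no interval, so $O=\{k\in(0,1):F'(k)\ne0\}$ is dense. For $k\in O$, (2.1) says that

$$1_{\{u>k\}}(y)=1_{E_k}(y_1+m(k)y_2),\qquad m=G'/F',$$

for some $E_k\subset\mathbb R$. Hence $u$ has an $L^1_{loc}$ trace $\bar u$ on the boundary, with $\{\bar u>k\}\subset E_k\subset\{\bar u\ge k\}$. Since $g$ is affine on the boundary, $F(\bar u)$ is a constant $c$. If $\bar u$ is constant, then so is $u$.

Otherwise there is a component $(k_1,k_2)$ of $\{F\ne c\}$, with $F(k_1)=F(k_2)=c$, such that $E=\{\bar u\ge k_2\}$ and its complement are both non-null. For $k<k'$ in $O\cap(k_1,k_2)$ we have $E_k=E_{k'}=E$. Therefore

$$1_E(y_1+m(k')y_2)\le1_E(y_1+m(k)y_2)\quad\text{a.e. in }\{y_2>0\}.$$

So $1_E$ is nonincreasing if $m(k')>m(k)$, and nondecreasing if $m(k')<m(k)$. It cannot be both, so $m$ is monotone on $O\cap(k_1,k_2)$. In particular $m$ is locally bounded in $(k_1,k_2)$. But $F'$ has a zero in this interval by Rolle's theorem, and $G'\ne0$ there. This is a contradiction. ∎

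**Proposition 2.2.** *If $h$ is tame, there are Borel sets $J,\mathcal N\subset\Omega$ with the following properties.*

1. *$\mathcal N$ is purely unrectifiable and has σ-finite length.*
2. *Outside $J\cup\mathcal N$, every blow-up is some $\ell_v$.*
3. *At each point of $J$, the blow-up is unique and is a wedge $W_{u^-u^+}$. The set $J$ is a countable disjoint union of subsets of $C^1$ graphs $x=\chi(t)$, with $|\chi'|\le V$. On these subsets, $\chi'$ is the speed of the wedge.*
4. *For each $\delta>0$, the set $J_\delta=\{z\in J:|u^+-u^-|\ge\delta\}$ has finite length.*

*In particular, $\nabla h=X(h_x)$ a.e., and $h_x$ is a weak solution.*

*Proof.* By (F2), the set where $\nu$ has positive upper density has σ-finite length. Outside this set, blow-ups are reversible in the plane, hence linear. Decompose the set by (F3).

At $\mathcal H^1$-a.e. point $z$ of each arc $A$, the restriction $h|_A$ is differentiable and $\nu(B_r(z)\setminus A)=o(r)$. Let $\mathcal N$ consist of the unrectifiable part and the exceptional null subsets of the arcs.

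At any remaining point of an arc, every blow-up is linear on the tangent line and reversible on both sides of it. By Lemma 2.1 it equals some $\ell_\alpha$ on one side and some $\ell_\beta$ on the other. The tangential derivative of $h$ confines $\alpha$ and $\beta$ to a fixed level set of $F$, which is totally disconnected. The set of blow-ups is connected, since it is the limit set of the precompact continuous curve $r\mapsto h^{z,r}$. So the blow-up is unique.

Let $J$ be the set of such points with $\alpha\ne\beta$. There the tangent line is $\{\ell_\alpha=\ell_\beta\}=\{x=st\}$, with $|s|\le V-1$. This proves 1–3.

For 4, it suffices by (F2) to bound the lower density of $\nu$ away from zero on $J_\delta$. If no such bound holds, a diagonal sequence in the definition of tameness produces a reversible wedge with $|\alpha-\beta|\ge\delta$. A wedge is the maximum or the minimum of $\ell_\alpha$ and $\ell_\beta$, so every convex combination of these two functions touches it. Reversibility would then make $f$ affine between $\alpha$ and $\beta$. ∎

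For a weight $m\ge0$, define

$$c_m(\alpha,\beta)=\int m\,\rho_{\alpha\beta}^+\,dv,\qquad \mathcal J_m(h)=\int_Jc_m(u^-,u^+)\,dt.$$

Here $\int_J\cdots dt$ means $\int_0^T\sum_{x:(t,x)\in J}\cdots dt$.

**Lemma 2.3.** *Let $u$ be a weak solution, and suppose $\mu_\eta$ is a finite measure. Assume either that $\eta=f$, or that $\eta$ is strictly convex and $f$ is strictly convex or strictly concave. Then the height of $u$ is tame. Moreover, for every entropy $\tilde\eta$ such that $\mu_{\tilde\eta}$ is a finite measure,*

$$\mu_{\tilde\eta}|_J=\Big(\int\tilde\eta''\rho_{u^-u^+}\,dv\Big)\,dt|_J. \tag{2.2}$$

*Proof.* We use a test function argument from [DOW2]. Put $Y=(\eta,q)$ and

$$\begin{aligned}\Lambda(v,w)&=(X(v)-X(w))\cdot(Y(v)-Y(w))\\&=\frac12\int_w^v\!\!\int_w^v(f'(k)-f'(l))(\eta'(k)-\eta'(l))\,dk\,dl.\end{aligned}$$

In both cases $\Lambda$ has a fixed strict sign off the diagonal.

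Take $\nu=|\mu_\eta|$. Let $h_n=h^{z_n,r_n}\to g$ be as in the definition, and put $u_n=(h_n)_x$. Then $\operatorname{div}Y(u_n)\to0$ in total variation on $B_1$. Suppose $g-\phi$ has a local maximum at $z_0$. We may assume it is strict and equal to $0$.

For small $\kappa>0$ and large $n$, the function $\zeta=(h_n-\phi+\kappa)^+$, restricted to a fixed small disc about $z_0$, has compact support. The set $\{\zeta>0\}$ contains a disc independent of $n$, and it shrinks to $z_0$ as $n\to\infty$ and then $\kappa\to0$. We have

$$\int\nabla\zeta=0,\qquad \lim_{n\to\infty}\int Y(u_n)\cdot\nabla\zeta=0.$$

Let $\langle\cdot\rangle$ be a limit point of the distribution of $u_n$ on $\{\zeta>0\}$, with limits taken in that order. The two identities give

$$\langle X\rangle=\nabla\phi(z_0),\qquad\langle X\cdot Y\rangle=\langle X\rangle\cdot\langle Y\rangle.$$

So $\Lambda$ has mean zero under the product law, and $\langle\cdot\rangle$ is a point mass. Hence $\nabla\phi(z_0)=X(v)$ for some $v$. Minima are treated in the same way. Thus $h$ is tame.

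At $\mathcal H^1$-a.e. $z\in J$ we have $|\mu_\eta|(B_r(z))=O(r)$. Put $u_r=(h^{z,r})_x$, and let $\varphi\ge0$ be a test function supported to the left of the wedge line. Since $h^{z,r}\to\ell_{u^-}$ uniformly on its support, integration by parts gives

$$\int\varphi\,\Lambda(u_r,u^-)=\int\varphi\,(Y(u_r)-Y(u^-))\cdot\nabla(h^{z,r}-\ell_{u^-})\to0.$$

The same holds on the right. So $u_r$ converges in $L^1_{loc}$ to the pure jump, and the rescalings of $\mu_{\tilde\eta}$ converge to the entropy production of the wedge.

The measure $\mu_{\tilde\eta}$ is the divergence of a bounded field, so it vanishes on $\mathcal H^1$-null sets. It therefore has a density with respect to $dt$ on each graph. By (F2) and Lebesgue differentiation, the limit just computed identifies this density a.e. on $J$. ∎

If $u$ has a kinetic measure, the lemma applies with $\eta=f$ and gives

$$\rho|_{[0,1]\times J}=\rho_{u^-u^+}(v)\,dv\,dt|_J,\qquad\text{hence}\qquad \mathcal J_{D/a^2}(h)\le H(u). \tag{2.3}$$

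## 3. Only the large jumps matter

**Lemma 3.1.** *Let $h$ be tame, $0\le t_0<t_1\le T$ and $x_1\in\mathbb R$. Let $\triangle=\{(t,x):t_0\le t\le t_1,\ |x-x_1|\le V(t_1-t)\}$. For every $\delta>0$,*

$$|h(t_1,x_1)-S_{t_1-t_0}h(t_0)(x_1)|\le4V\delta\,(t_1-t_0)+4\|f\|_\infty\,\mathcal H^1(J_\delta\cap\triangle).$$

*Proof.* Put $g(t)=S_{t-t_0}h(t_0)$. By (F3) there are arbitrarily small $\vartheta\in(0,1/(2V))$ such that the tilted time $\tau(t,x)=t+\vartheta(x-x_1)$ maps $\mathcal N\cap\triangle$ to a null set. Put $\sigma_0=t_0+\vartheta V(t_1-t_0)$ and

$$M(\sigma)=\max\{|g-h|(z):z\in\triangle,\ \tau(z)\le\sigma\},\qquad\sigma_0\le\sigma\le t_1.$$

The base of $\triangle$ lies in $\{\tau\le\sigma_0\}$, and $|\partial_t(g-h)|\le2\|f\|_\infty$. Moving points backward in time shows that $M$ is $2\|f\|_\infty$-Lipschitz and that $M(\sigma_0)=O(\vartheta)$.

Let $\sigma\in(\sigma_0,t_1)$ lie outside $\tau((\mathcal N\cup J_\delta)\cap\triangle)$, and suppose $M'(\sigma)>0$. Then the maximum is attained at a point $z=(t,x)$ with $\tau(z)=\sigma$, and $t_0<t<t_1$. For small $r$, the segment $b_r=\{t-r\}\times[x-Vr,x+Vr]$ lies in $\triangle\cap\{\tau\le\sigma-r/2\}$.

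A blow-up of $h$ at $z$ is either linear or a wedge with jump less than $\delta$. So there is an affine solution $\ell$ with $\ell(z)=h(z)$ and

$$|h-\ell|\le2V\delta r+o(r)\quad\text{on }b_r,$$

along a sequence $r\to0$. Apply (F1) to $g$ and $\ell$:

$$M(\sigma)=|g-\ell|(z)\le\max_{b_r}|g-\ell|\le M(\sigma-r/2)+2V\delta r+o(r).$$

Hence $M'(\sigma)\le4V\delta$. The excluded values of $\sigma$ have measure at most $2\mathcal H^1(J_\delta\cap\triangle)$. Integrate $M'$ and let $\vartheta\to0$. ∎

**Proposition 3.2.** *Let $h$ be tame and $\delta>0$. There are a compact set $\Gamma\subset J$ with finite time sections $\Gamma_t$, and a measure $\omega$ on $[0,T]$ of mass at most $\delta$, with the following property. For each $t\in(0,T)$ and all sufficiently small $r$,*

$$|h(t+r',x)-S_{r'}h(t)(x)|\le\omega([t,t+r]) \tag{3.1}$$

*whenever $0\le r'\le r$ and $\operatorname{dist}(x,\Gamma_t)\ge3Vr$.*

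*Proof.* Let $\delta'>0$ be small. Choose a compact $\Gamma\subset J_{\delta'}$, contained in finitely many of the graphs, with $\mathcal H^1(J_{\delta'}\setminus\Gamma)\le\delta'$. Put

$$\omega(I)=4V\delta'|I|+4\|f\|_\infty\mathcal H^1\big((J_{\delta'}\setminus\Gamma)\cap(I\times\mathbb T)\big).$$

Fix $t$. By compactness, for small $r$ all points of $\Gamma$ with times in $[t,t+r]$ lie on graphs through $\{t\}\times\Gamma_t$. They are therefore within $Vr$ of $\Gamma_t$. So the cone of Lemma 3.1 with apex $(t+r',x)$ misses $\Gamma$, and (3.1) follows. ∎

**Choice of strips.** Suppose $\mathcal J_m(h)<\infty$, and put $c_\Gamma(t)=\sum_{x\in\Gamma_t}c_m(u^-,u^+)$. At a Lebesgue point $t$ of $c_\Gamma$ we have $rc_\Gamma(t)\le\int_t^{t+r}c_\Gamma+\delta r/T$ for small $r$.

Suppose a threshold $r_0(t)>0$ is given for a.e. $t$. By Vitali's covering theorem, there are finitely many disjoint intervals $[t_k,t_k+r_k]\subset(0,T)$ with

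$$r_k<\min(r_0(t_k),\delta),\qquad\sum_kr_k\ge T-\delta,\qquad\sum_kr_kc_\Gamma(t_k)\le\mathcal J_m(h)+\delta. \tag{3.2}$$

We call these intervals *strips*, and the complementary intervals *gaps*. On any interval $[t,t+r]$ we have the trivial bound

$$\|h(t+r)-S_rh(t)\|_\infty\le2\|f\|_\infty r. \tag{3.3}$$

## 4. Recovery sequences

Equation (1.4) has a unique solution in $\mathcal X\cap L^2(0,T;H^1)$. Existence follows by smooth approximation and the energy estimate below. Uniqueness follows from the $L^1$ computation in Lemma 5.1, without the noise. The interval $[0,1]$ is invariant because $a(0)=a(1)=0$.

The next lemma is the periodic form of results in [BBMN].

**Lemma 4.1.** *Suppose $\varepsilon\to0$ along a sequence and $\mathcal C_\varepsilon(\psi_\varepsilon)\le M$. Then $w^{\varepsilon,\psi_\varepsilon}$ is precompact in $\mathcal X$, and every limit point $u$ has $H(u)\le M$.*

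*Proof.* Multiplying (1.4) by $w$ gives $\varepsilon\int_\Omega w_x^2\le C(1+M)$. So $R=\frac\varepsilon2D(w)w_x-a(w)\psi$ tends to $0$ in $L^2$, and $w_xR$ is bounded in $L^1$. For $\eta\in C^2[0,1]$,

$$\eta(w)_t+q(w)_x=(\eta'(w)R)_x-\eta''(w)w_xR.$$

Since $f$ is affine on no interval, the Murat–Tartar compensated compactness theorem [Ta] gives precompactness in $L^1$. The equation gives equicontinuity in $H^{-1}$. Limit points are weak solutions starting from $u_0$.

Any vague limit of the measures $-\delta_{w(z)}(dv)\,w_xR\,dz$ is a kinetic measure for the limit. Finally,

$$-w_xR\le\frac{a(w)^2}{D(w)}\,\frac{\psi^2}{2\varepsilon},$$

which gives $H(u)\le M$. ∎

The height $g$ of a solution of (1.4) satisfies $\mathcal Lg=0$, where

$$\mathcal Lg=g_t+f(g_x)+a(g_x)\psi-\frac\varepsilon2D(g_x)g_{xx}.$$

**Lemma 4.2.** *Let $\psi$ be bounded uniformly in $\varepsilon$, and let $g$ be such a height. Let $\tilde g$ have slopes in $[0,1]$, with $\tilde g_{xx}$ uniformly locally square integrable. Assume $|\mathcal L\tilde g|\le C$ and $|g-\tilde g|(0,x)\le C(1+|x|)$. There is a constant $K$, depending only on $f,a,D$ and the bound on $\psi$, such that for $0\le t\le r$,*

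$$|g-\tilde g|(t,x_0)\le\sup_{|x-x_0|\le Kr}|g-\tilde g|(0,x)+r\sup_{[0,r]\times\{|x-x_0|\le Kr\}}|\mathcal L\tilde g|+o(1). \tag{4.1}$$

*Here $o(1)\to0$ as $\varepsilon\to0$, locally uniformly in $x_0$. If $g-\tilde g$ is periodic, then*

$$\|(g-\tilde g)(t)\|_\infty\le\|(g-\tilde g)(0)\|_\infty+t\|\mathcal L\tilde g\|_\infty. \tag{4.2}$$

*Proof.* The function $z=\pm(g-\tilde g)$ satisfies

$$z_t+bz_x-\frac\varepsilon2(\bar Dz_x)_x\le|\mathcal L\tilde g|,$$

where $b$ is bounded and $\min D\le\bar D\le\max D$. Let $m_0,m_1$ be the two suprema in (4.1). Put

$$y=(z-m_0-m_1t)^+,\qquad\zeta=e^{-(|x-x_0|+Kt/2)/\varepsilon}.$$

Test the inequality with $y\zeta$. The cross terms are at most $Cy|y_x|\zeta$. For large $K$, they are absorbed by the dissipation and by the term containing $\zeta_t$. This gives

$$\frac d{dt}\int y^2\zeta\le\int\big((|\mathcal L\tilde g|-m_1)^+\big)^2\zeta.$$

Both $y(0)$ and the source vanish on $|x-x_0|\le Kr$. Hence $\int y^2\zeta=O(e^{-Kr/\varepsilon})$ for $t\le r$, and so $\int_{|x-x_0|\le\varepsilon}y^2=O(e^{-Kr/(2\varepsilon)})$. Since $y$ is 1-Lipschitz in $x$, (4.1) follows.

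For (4.2), use global suprema and integrate over one period with $\zeta=e^{-Kt/(2\varepsilon)}$. ∎

**Proposition 4.3.** *Let $h$ be tame, $u=h_x$ and $u(0)=u_0$. Suppose $\mathcal J:=\mathcal J_{D/a^2}(h)<\infty$. Then there are controls $\psi_\varepsilon$ such that*

$$\limsup\mathcal C_\varepsilon(\psi_\varepsilon)\le\mathcal J,\qquad w^{\varepsilon,\psi_\varepsilon}\to u\text{ in }\mathcal X.$$

*In particular $H(u)\le\mathcal J$. Under (1.3), we may also arrange that $w^{\varepsilon,j^\varepsilon*\psi_\varepsilon}\to u$ in $\mathcal X$.*

*Proof.* Fix $\delta>0$, and take $\Gamma$ and $\omega$ from Proposition 3.2.

*Step 1: one wedge.* Fix $\alpha\ne\beta$. Write $\varrho=\rho_{\alpha\beta}$ and $\varsigma=\operatorname{sgn}(\beta-\alpha)$. Let $\phi$ pass from $\alpha$ to $\beta$ on a bounded interval according to

$$\tfrac12D(\phi)\phi'=\varsigma(|\varrho(\phi)|+\delta),$$

and extend it by constants. Put

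$$\Psi=2\varsigma\,\frac{(\varrho(\phi)-\delta)^+}{a(\phi)}.$$

Since $\varrho(\alpha)=\varrho(\beta)=0$, the function $\Psi$ is Lipschitz and compactly supported. This holds even if $\alpha$ or $\beta$ lies in $\{0,1\}$. Changing variables to $v=\phi$,

$$\frac12\int\Psi^2=\int\frac D{a^2}\,\frac{((\varrho-\delta)^+)^2}{|\varrho|+\delta}\,dv\le c_{D/a^2}(\alpha,\beta).$$

The travelling wave

$$\tilde g(t,x)=W_{\alpha\beta}(t,st)+\int_0^{x-st}\phi(y/\varepsilon)\,dy$$

is within $O(\varepsilon)$ of the wedge. With the control $\Psi((x-st)/\varepsilon)$, its residual vanishes outside the transition layer. Inside the layer,

$$\mathcal L\tilde g=\varsigma\big[-\varrho+2(\varrho-\delta)^+-|\varrho|-\delta\big](\phi).$$

Thus $|\mathcal L\tilde g|\le3\delta$.

*Step 2: one strip.* Fix $t$. Let $x_i$ be the points of $\Gamma_t$, with wedges $W_i$, speeds $s_i$ and profiles $\Psi_i$. On $[t,t+r]$, use the periodic extension of

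$$\psi(t+t',x)=\sum_i\Psi_i\big((x-x_i-s_it')/\varepsilon\big).$$

Take $K\ge3V$ from Lemma 4.2. It does not depend on $r$. Now take $r$ so small that (3.1) holds, the points $x_i$ and their integer translates are more than $10Kr$ apart, and

$$|h(t+t',x_i+y)-h(t,x_i)-W_i(t',y)|\le\delta r\qquad(0\le t'\le r,\ |y|\le3Kr).$$

For small $\varepsilon$, the control costs at most $rc_\Gamma(t)$.

Start the controlled equation from $h(t)$. Within $2Kr$ of $x_i$, compare with the travelling wave by (4.1). The distance to $h$ is then at most $5\delta r+o(1)$.

At any other point, the control vanishes within distance $Kr$ for small $\varepsilon$. There we compare with the uncontrolled solution, and use (F1) and (3.1). So throughout the strip the distance to $h$ is at most

$$5\delta r+\omega([t,t+r])+o(1).$$

*Step 3: all strips.* Choose strips as in (3.2), and put $\psi=0$ on the gaps. By (4.2), the errors on successive intervals add. Using (3.3) on the gaps, the controlled height $g^\varepsilon$ started from $h(0)$ satisfies

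$$\limsup_{\varepsilon\to0}\|g^\varepsilon-h\|_\infty\le(5T+1+2\|f\|_\infty)\delta.$$

Its cost is at most $\mathcal J+\delta$.

Since $\|\psi_x\|_\infty=O(1/\varepsilon)$, (1.3) gives $\|j^\varepsilon*\psi-\psi\|_\infty\to0$. By (4.2), the same error bound holds with the control $j^\varepsilon*\psi$, whose cost is no larger.

Now let $\delta\to0$ sufficiently slowly with $\varepsilon$. The heights converge uniformly to $h$. Lemma 4.1 upgrades this to convergence in $\mathcal X$, and gives $H(u)\le\mathcal J$. ∎

**Proof of Theorem B.** Lemma 4.1 gives the liminf inequality. If $H(u)<\infty$, then Lemma 2.3, (2.3) and Proposition 4.3 give a recovery sequence. ∎

As the Γ-limit of an equicoercive family, $H$ has compact level sets.

**Corollary 4.4.** *Let $h$ be tame. Let $\eta$ be an entropy with $\inf\eta''>0$ and $\mathcal J_{\eta''}(h)<\infty$. Then $u=h_x$ has a kinetic measure, and*

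$$\rho^+=\rho^+_{u^-u^+}(v)\,dv\,dt|_J,\qquad\|\mu_\eta^+\|\le\mathcal J_{\eta''}(h).$$

*Proof.* The results above hold with any compact interval in place of $[0,1]$. Extend $f$ to a $C^2$ function on $[-1,2]$ that is affine on no interval. Take $D=1$ and $u_0=u(0)$, and choose $a$ equal to $1$ on $[0,1]$ and vanishing at $-1$ and $2$.

Since $\mathcal J_1(h)<\infty$, Proposition 4.3 gives a kinetic measure, necessarily carried by $[0,1]\times\Omega$. Its positive part has mass at most $\mathcal J_1(h)$. By (2.3), the part over $J$ already has this mass. This proves the formula for $\rho^+$.

For the inequality, approximate $\eta$ in $W^{1,1}$ by entropies $\eta_n\in C^2[0,1]$ with $0\le\eta_n''\le\eta''$. For $0\le\varphi\le1$ we get $\mu_\eta(\varphi)=\lim\mu_{\eta_n}(\varphi)\le\int\eta''d\rho^+$. ∎

**Proof of Theorem D.** Given $0\le\varphi\le1$, choose a cutoff $\zeta(t)$ with $\varphi\le\zeta\le1$ and total variation $2$. Then

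$$-\mu_\eta(\varphi)=\mu_\eta(\zeta-\varphi)-\mu_\eta(\zeta)\le\|\mu_\eta^+\|+2\|\eta\|_\infty.$$

So $\mu_\eta$ is a finite measure, and the height is tame by Lemma 2.3. Each $\rho_{\alpha\beta}$ has a constant sign, so (2.2) gives

$$\mathcal J_{\eta''}(h)=\mu_\eta^+(J)\le\|\mu_\eta^+\|. \tag{4.3}$$

Now apply Corollary 4.4. For the concentration of $\rho^-$, apply the same argument to $u(T-t,-x)$. ∎

## 5. The stochastic PDE

The next lemma uses a smoothed $L^1$ norm, as in [DZZ] and [Ma].

**Lemma 5.1.** *Suppose $u$ solves (1.2) with the additional drift $-(a(u)\psi_\varepsilon)_x$. Suppose $\psi_\varepsilon$ is adapted and $\sup_\varepsilon\mathbb E\,\mathcal C_\varepsilon(\psi_\varepsilon)<\infty$. Then $\mathbb E\,d(u,w^{\varepsilon,\psi_\varepsilon})\to0$.*

*Proof.* Write $w=w^{\varepsilon,\psi_\varepsilon}$ and $z=u-w$. For an orthonormal basis $(e_k)$ of $L^2(\mathbb T)$,

$$\varepsilon^{2\gamma}\sum_k\big|(a(u)\,j^\varepsilon*e_k)_x\big|^2\le C\varepsilon\kappa_\varepsilon(1+\varepsilon u_x^2).$$

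Itô's formula for $\int u^2$, and the energy estimate for $w$, give $\varepsilon\,\mathbb E\int_\Omega(u_x^2+w_x^2)\le C$.

Let $l(z)=\sqrt{z^2+\vartheta^2}$, so that $l''\le1/\vartheta$ and $z^2l''\le\vartheta$. Apart from the Itô correction, the drift of $\int l(z)$ is

$$\int l''(z)z_x\Big[f(u)-f(w)+(a(u)-a(w))\psi_\varepsilon-\frac\varepsilon2(D(u)-D(w))w_x-\frac\varepsilon2D(u)z_x\Big].$$

By Young's inequality, this is at most $C\vartheta\int(\varepsilon^{-1}(1+\psi_\varepsilon^2)+\varepsilon w_x^2)$. Therefore

$$\sup_t\mathbb E\|z(t)\|_1\le C\vartheta/\varepsilon+C\varepsilon\kappa_\varepsilon/\vartheta.$$

With $\vartheta=\varepsilon\sqrt{\kappa_\varepsilon}$, the right side tends to $0$.

The equation for $z$ and Doob's inequality give

$$\mathbb E\sup_t\|z(t)\|_{H^{-1}}^2\le C\,\mathbb E\int_\Omega\big(z^2+\psi_\varepsilon^2+\varepsilon^2u_x^2+\varepsilon^2w_x^2\big)+C\varepsilon^{2\gamma}\|j^\varepsilon\|_2^2.$$

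Since $|z|\le1$, this also tends to $0$. ∎

**Proof of Theorem A.** *Lower bound.* Let $H(u)<\infty$, and let $O$ be a neighbourhood of $u$. Take the deterministic controls $\psi_\varepsilon$ of Proposition 4.3. Let $Q_\varepsilon$ be the Girsanov measure under which $\mathcal W+\varepsilon^{-\gamma}\int_0^\cdot\psi_\varepsilon\,dt$ is a cylindrical Brownian motion. Then

$$\mathrm{Ent}(Q_\varepsilon|P)=\varepsilon^{1-2\gamma}\mathcal C_\varepsilon(\psi_\varepsilon).$$

Lemma 5.1, applied with the control $j^\varepsilon*\psi_\varepsilon$, gives $Q_\varepsilon(u^\varepsilon\in O)\to1$. By (F4) and (2.3),

$$\liminf\varepsilon^{2\gamma-1}\log P(u^\varepsilon\in O)\ge-H(u).$$

*Upper bound.* This is due to Mariani, and it also follows from our lemmas. Let $F$ be closed, and suppose $-\varepsilon^{2\gamma-1}\log P(u^\varepsilon\in F)\to M<\infty$ along a sequence. By Föllmer's representation [Fö], the measure $Q_\varepsilon=P(\cdot\,|\,u^\varepsilon\in F)$ corresponds as above to an adapted control with $\mathbb E_{Q_\varepsilon}\mathcal C_\varepsilon(\psi_\varepsilon)\to M$.

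Fix $\delta>0$. By Markov's inequality and Lemma 5.1, we can choose sample points at which $u^\varepsilon\in F$, the cost is at most $M+\delta$, and $d(u^\varepsilon,w^{\varepsilon,j^\varepsilon*\psi_\varepsilon})\to0$. Lemma 4.1 gives $\inf_FH\le M+\delta$. ∎

## 6. The exclusion process

In this section $f$ and $\eta$ are as in Theorem C. Lemmas 6.1–6.3 hold for every $p\ne\frac12$ in $[0,1]$. The *adjoint* process has $p$ replaced by $1-p$, and so has flux $-f$. We omit integer parts when they do not matter.

### 6.1 Heights and locality

Define $\mathsf h(t,x)$, for $x\in\mathbb Z$, by $\mathsf h(t,x)-\mathsf h(t,x-1)=\xi_t(x)$. The height at $x$ decreases by one when a particle jumps from $x$ to $x+1$, and increases by one at the opposite jump.

Attach to each site two Poisson clocks, of rates $p$ and $1-p$. When they ring, they replace $\mathsf h(x)$ respectively by

$$\max\{\mathsf h(x-1),\mathsf h(x+1)-1\},\qquad\min\{\mathsf h(x-1)+1,\mathsf h(x+1)\}. \tag{6.1}$$

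These maps are monotone and commute with adding constants. So if two heights on the ring have the same particle number and use the same clocks, their supremum distance does not increase.

Put $h^N(t,x)=N^{-1}\mathsf h(Nt,Nx)$, interpolated linearly in $x$, with $h^N(0,0)=0$ unless stated otherwise. Supremum norms are taken over $x\in[0,1]$.

**Lemma 6.1.** *For large $n$ there is an event $A_x$, of probability at least $1-e^{-9n}$, that depends only on the clocks in $[0,n]\times[x-10n,x+10n]$. On $A_x$, any two evolutions using these clocks in this box satisfy*

$$(\mathsf h-\mathsf h')(n,x)\le\max_{|y-x|\le10n}(\mathsf h-\mathsf h')(0,y).$$

*Proof.* After an update (6.1), the difference at the updated site is at most the larger of the differences at its two neighbours. Trace this inequality back to time $0$. The range of the backward paths on each side is dominated by a Poisson variable of mean $n$. Such a variable exceeds $k$ with probability at most $(en/k)^k$. ∎

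We use Rezakhanlou's hydrodynamic limit [Re] in the following form.

**(HL)** Suppose the rescaled initial heights are independent of the clocks and converge locally uniformly in probability to $g$. Then the rescaled height at $(t,x)$ converges in probability to $S_tg(x)$.

Indeed, Lemma 6.1 reduces this statement to product initial laws on $\mathbb Z$ with finitely many particles, where the height is a particle count. The same lemma transfers it to the ring, and to an interval at distance more than $10t$ from its ends.

Let $\mathcal K$ be the compact set of heights with $h(0,x)=\int_0^xu_0$ and $|h_t|\le2$. For every $\delta>0$,

$$N^{-1}\log P(\operatorname{dist}(h^N,\mathcal K)>\delta)\to-\infty. \tag{6.2}$$

To see this, cover $\Omega$ by a grid of squares of side $\kappa$. Outside an event of probability $e^{-c_\kappa N^2}$, each square contains at most $2\kappa^2N^2$ clock rings. Averaging the height over the width of a square then gives $|h^N(t,x)-h^N(t',x)|\le2|t-t'|+C\kappa$. Taking $\kappa$ small proves (6.2), by the Arzelà–Ascoli argument.

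### 6.2 A time-reversal identity

Fix $\alpha\ne\beta$ in $(0,1)$. Put

$$\lambda_v=\log\frac v{1-v},\qquad\theta=\lambda_\alpha-\lambda_\beta,\qquad\pi(\alpha,\beta)=\int\frac{\rho_{\alpha\beta}(v)}{v(1-v)}\,dv.$$

Direct integration gives

$$\pi(\alpha,\beta)=\theta\,W_{\alpha\beta}(1,s)+(2p-1)(\alpha-\beta)+s\log\frac{1-\alpha}{1-\beta}. \tag{6.3}$$

We have $|\pi|\le|\theta|\max|\rho_{\alpha\beta}|$. Also $|\pi|\le1$, because $|\rho_{\alpha\beta}|\le|f|$. The function $\pi$ extends continuously to $\alpha,\beta\in[0,1]$. For $p>\frac12$ it has the sign of $\alpha-\beta$, and $c_{\eta''}=\pi^+$.

The *open system* of size $L>n+1$ lives on the sites $-L+1,\dots,L$. Across each bond $(x,x+1)$ with $|x|\le L$, particles move right at rate $p\,\xi(x)(1-\xi(x+1))$ and left at rate $(1-p)\xi(x+1)(1-\xi(x))$. Here we set $\xi(-L)=\alpha$ and $\xi(L+1)=\beta$.

Let $\mathsf m_y$ be the product law with density $\alpha$ at sites $\le y$ and density $\beta$ at sites $>y$. Start the open system from $\mathsf m_0$, and denote its height by $\mathsf k$, with $\mathsf k(0,0)=0$.

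**Lemma 6.2.** *Let $y=\lfloor sn\rfloor$. Run the adjoint open system from $\mathsf m_y$ for time $n$, and reverse its path. The resulting law has a density $Z$ with respect to the law of the open system. This density is a function of $\mathsf k(n,y)$ that does not depend on $L$, and*

$$\log Z=\theta\big(\mathsf k(n,y)-W_{\alpha\beta}(n,y)\big)+n\pi(\alpha,\beta)+O(1). \tag{6.4}$$

The relation $\mathbb EZ=1$ is an identity of Rains–Emrah–Janjigian–Seppäläinen type; see [LS] and the references there.

*Proof.* Put $\Delta_\pm=\mathsf k(n,\pm L)-\mathsf k(0,\pm L)$. The ratio of the path densities has three factors.

The initial laws contribute

$$\frac{\mathsf m_y(\xi_n)}{\mathsf m_0(\xi_0)}=\Big(\frac{1-\alpha}{1-\beta}\Big)^y\exp\{\theta\mathsf k(n,y)-\lambda_\alpha\Delta_-+\lambda_\beta\Delta_+\}.$$

A bulk jump has the same rate as its reversal in the adjoint system. The boundary jumps contribute $\exp\{\lambda_\alpha\Delta_--\lambda_\beta\Delta_+\}$.

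The total jump rate minus the adjoint total jump rate is

$$(2p-1)\sum_{|x|\le L}(\xi(x)-\xi(x+1))=(2p-1)(\alpha-\beta).$$

So the holding times contribute $\exp\{(2p-1)(\alpha-\beta)n\}$.

Multiply the three factors and use (6.3). ∎

### 6.3 The upper bound

**Lemma 6.3.** *Let $h$ be a height and $I<\infty$. Suppose that along a subsequence, for some deterministic initial configurations and some $\delta_N\to0$,*

$$P(\|h^N-h\|_\infty\le\delta_N)\ge e^{-N(I+o(1))}. \tag{6.5}$$

*Then there is a measure $\nu$ of mass at most $I$ with the following property. Let $R=[t,t+r]\times[x-12r,x+12r]\subset\Omega$, with $r<1/24$. Let $\alpha\ne\beta$ lie in $(0,1)$, and put $\Phi(t',y)=h(t+t',x+y)-W_{\alpha\beta}(t',y)$. Then*

$$\nu(R)\ge\min\{9r,\Xi\},\qquad\Xi=\theta\Phi(r,sr)-\max_{|y|\le12r}\theta\Phi(0,y)+r\pi(\alpha,\beta). \tag{6.6}$$

*Proof.* Let $Q_N$ be the law of the clocks conditioned on the event in (6.5). Divide the clocks into cells, one for each site and unit time interval, and order the cells. Under $P$ the cells are independent.

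The chain rule gives $\mathrm{Ent}(Q_N|P)=\sum_ie_i$, where $e_i\ge0$ is the conditional relative entropy of cell $i$ given the earlier cells. By convexity, the marginal on any set $S$ of cells has relative entropy at most $\sum_{i\in S}e_i$. Place mass $e_i/N$ at the rescaled position of cell $i$. Let $\nu$ be a weak limit point of these measures.

Put $n=Nr$. Run an open system of size $12n$ with the clocks in the box $NR$, using independent randomness for its initial state and boundary clocks. Fix $\kappa>0$. Let $B_N$ be the event that locality fails at the site $sn$, measured from the centre of the box, or that $\log Z\ge N(\Xi-\kappa)$.

By Lemma 6.1, (6.4) and the law of large numbers for $\mathsf m_0$, we have $Q_N(B_N)\to1$. Since $\mathbb EZ=1$,

$$P(B_N)\le e^{-9n}+e^{-N(\Xi-\kappa)}.$$

The event $B_N$ depends only on the clocks in the box and the added randomness. Apply (F4) to this marginal. Since $R$ is closed, letting $N\to\infty$ and then $\kappa\to0$ gives (6.6). ∎

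**Proposition 6.4.** *Let $p>\frac12$, and let $h\in\mathcal K$ satisfy (6.5). Then $I_{JV}(h_x)\le I$.*

*Proof. Tameness.* Let $g$ be a limit of rescalings $h^{z_n,r_n}$ with $\nu(B_{r_n}(z_n))=o(r_n)$. By scaling and (6.6), the quantity $\Xi$ computed for $g$ is nonpositive on every box in $B_1$. Divide by $|\theta|$, and let $\alpha,\beta\to v\in[0,1]$, with either sign of $\theta$. We obtain

$$\pm(g-\ell_v)(t+r,x+f'(v)r)\le\max_{|y-x|\le12r}\pm(g-\ell_v)(t,y).$$

Suppose $g-\phi$ has a local maximum at $z$. Take $v=\phi_x(z)$, and choose the box so that $(t+r,x+f'(v)r)=z$. The inequality with the upper sign gives

$$0\le-r(\phi_t(z)+f(v))+o(r).$$

So $g$ is a viscosity subsolution. The lower sign shows that it is a supersolution.

The uniform law on $\{0,1\}^N$ is invariant, and its time reversal is the stationary adjoint process. Each configuration has probability $2^{-N}$. Hence, for some deterministic initial configurations, the adjoint process satisfies (6.5) for the height $h(T-t,x)-h(T,0)$, with $I+\log2$ in place of $I$.

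The same argument now gives a second finite measure, which yields the viscosity inequalities backward in time. The sum of the two measures shows that $h$ is tame.

*The cost of the jumps.* Let $z=(t,x)\in J$ with $u^->u^+$. Take $\alpha=u^--\kappa$ and $\beta=u^++\kappa$, with $\kappa>0$ small. The two wedges have the same speed $s=(2p-1)(1-\alpha-\beta)$.

At time $0$ we have $W_{u^-u^+}\le W_{\alpha\beta}$. At $(r,sr)$ the opposite inequality holds, because $W_{\alpha\beta}(r,sr)=-(2p-1)\alpha\beta r$ and $\alpha\beta\ge u^-u^+$. So $\Xi\ge r\pi(\alpha,\beta)-o(r)$. Letting $r\to0$ and then $\kappa\to0$ in (6.6),

$$\liminf_{r\to0}\nu(R)/r\ge\pi(u^-,u^+).$$

On each graph, (F2) shows that the mass of $R$ off the graph is $o(r)$ at almost every point. Lebesgue differentiation therefore gives $\nu|_J\ge\pi^+(u^-,u^+)\,dt|_J$. Thus $\mathcal J_{\eta''}(h)\le I$, and Corollary 4.4 finishes the proof. ∎

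### 6.4 The lower bound

**Proposition 6.5.** *Let $p>\frac12$, let $I_{JV}(u)<\infty$, and let $h$ be the height of $u$. For every $\delta_0>0$,*

$$\liminf N^{-1}\log P(\|h^N-h\|_\infty\le\delta_0)\ge-I_{JV}(u).$$

*Proof.* By the proof of Theorem D, $h$ is tame and (4.3) holds. Fix $\delta>0$, and take $\Gamma$ and $\omega$ from Proposition 3.2.

*Step 1: one strip.* Fix $t\in(0,T)$. We claim that for all small $r$, and any deterministic rescaled initial heights converging to $h(t)$,

$$\liminf\frac1N\log P\Big(\|h^N(r)-h(t+r)\|_\infty\le\omega([t,t+r])+5\delta r\Big)\ge-r(c_\Gamma(t)+\delta). \tag{6.7}$$

At a point of $\Gamma_t$ with $u^-<u^+$, the wedge is a viscosity solution. So $h(t+r)-S_rh(t)=o(r)$ within $6r$ of that point, by (F1).

Let $x_i$ be the other points of $\Gamma_t$. Since $V\le2$, (3.1) gives, for small $r$,

$$|h(t+r,x)-S_rh(t)(x)|\le\omega([t,t+r])+\delta r\quad\text{if }\operatorname{dist}(x,\{x_i\})\ge6r. \tag{6.8}$$

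Choose $1>\alpha_i>\beta_i>0$ close to the traces at $x_i$. Write $W_i,\theta_i,\pi_i$ for the corresponding quantities. We can arrange that $\sum\pi_i\le c_\Gamma(t)+\delta$ and that, for all small $r$,

$$|h(t+t',x_i+y)-h(t,x_i)-W_i(t',y)|\le\delta r\qquad(0\le t'\le r,\ |y|\le50r). \tag{6.9}$$

Take $r$ so small that these boxes embed disjointly in $\Omega$. Put $n=Nr$.

Around each $Nx_i$, run two open systems with densities $\alpha_i,\beta_i$: an inner one of size $12n$ and an outer one of size $50n$. Both use the clocks of the ring in the bulk, and independent boundary clocks. Their initial states agree on the inner interval. Let $Z_i$ and $Z_i^{\rm out}$ be their densities from Lemma 6.2.

The $Z_i$ are independent and have mean one. Define the probability measure

$$Q=\Big(\prod_iZ_i\Big)P.$$

Under $Q$, the clocks outside the inner boxes keep their original law.

Fix a small $\kappa>0$. Let $F_i$ be the event that the outer height is within $\kappa n$ of $W_i$ at times $0$ and $n$, on $|y|\le35n$. Let $G_i$ be the event that $F_i$ holds and that locality holds at all sites within $24n$ of $Nx_i$.

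For the flux $-f$, the jump from $\alpha_i$ to $\beta_i$ is an entropy solution. So Lemma 6.2 and (HL) for the adjoint system give $\mathbb E[Z_i^{\rm out};F_i]\to1$. On $F_i$,

$$Z_i^{\rm out}\le e^{n(\pi_i+\theta_i\kappa)+O(1)}\le e^{2n}.$$

Also $P(F_i\setminus G_i)\le Cne^{-9n}$. On $G_i$ we have $Z_i=Z_i^{\rm out}$, by Lemma 6.1. Hence

$$Q(G_i)=\mathbb E[Z_i^{\rm out};G_i]\to1.$$

On $G_i$, compare the ring with the outer system, using Lemma 6.1 and (6.9). This gives

$$|h^N(r,x)-h(t+r,x)|\le2\delta r+2\kappa r+o(1)\qquad(|x-x_i|\le24r).$$

Now let $x$ be farther than $24r$ from every $x_i$. Consider the event that locality holds at $Nx$ and that $|h^N(r,x)-S_rh(t)(x)|\le\kappa r$. It depends only on clocks outside the inner boxes. So its $Q$-probability equals its $P$-probability, which tends to $1$ by (HL). Finitely many such $x$ suffice, because heights are 1-Lipschitz.

Together with (6.8), this shows that the intersection of the event in (6.7) with all the $G_i$ has $Q$-probability tending to $1$. On this intersection,

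$$\frac{dQ}{dP}\le\exp\Big\{n\sum_i(\pi_i+\theta_i\kappa)+O(1)\Big\}.$$

Letting $\kappa\to0$ proves (6.7).

*Step 2: all strips.* Choose strips as in (3.2), with $m=\eta''$. At the start of each strip and each gap, launch an auxiliary ring process from a deterministic approximation of $h$. Give it the same particle number and the same clocks as the true process.

Require the event in (6.7) on each strip. On each gap, require the auxiliary process to end within $o(1)$ of the limit in (HL), which has probability tending to $1$. These events use disjoint time intervals, so they are independent. Their intersection has probability at least

$$\exp\{-N(\mathcal J_{\eta''}(h)+(1+T)\delta+o(1))\}.$$

On this intersection the errors add, by the contraction property. With (3.3), this gives $\|h^N(t)-h(t)\|_\infty\le C\delta$ at the endpoints of all strips and gaps, where $C$ depends only on $T$.

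Consecutive endpoints are at most $\delta$ apart. So (6.2) extends the bound to all times, with a larger $C$, outside a superexponentially small event. Let $\delta\to0$ and use (4.3). ∎

**Proof of Theorem C.** Proposition 6.4 and a diagonal argument show that, for every $h\in\mathcal K$,

$$\mathcal I(h):=-\lim_{\delta\to0}\limsup_N\frac1N\log P(\|h^N-h\|_\infty\le\delta)\ge I_{JV}(h_x).$$

If $\mathcal I(h)<\infty$, then $h$ is tame, so it is the height of the weak solution $h_x$. For heights of weak solutions, Proposition 6.5 gives equality and the matching lower bound.

The function $\mathcal I$ is lower semicontinuous on the compact set $\mathcal K$. By (6.2) and a finite covering of $\mathcal K$, the local upper bounds give the upper bound for closed sets.

Finally, $\|h_x(t)-\tilde h_x(t)\|_{H^{-1}}\le C\|h(t)-\tilde h(t)\|_\infty$. The contraction principle therefore gives the LDP for $u^N=h^N_x$, with good rate function $I_{JV}$. ∎

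## References

- [AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.
- [AMT] F. Ancona, E. Marconi, L. Talamini, On the structure of entropy dissipation and regularity for quasi-entropy solutions to 1d scalar conservation laws and to isentropic Euler system with γ = 3, arXiv:2601.03739.
- [BBMN] G. Bellettini, L. Bertini, M. Mariani, M. Novaga, Γ-entropy cost for scalar conservation laws, *Arch. Ration. Mech. Anal.* 195 (2010).
- [DOW1] C. De Lellis, F. Otto, M. Westdickenberg, Structure of entropy solutions for multi-dimensional scalar conservation laws, *Arch. Ration. Mech. Anal.* 170 (2003).
- [DOW2] C. De Lellis, F. Otto, M. Westdickenberg, Minimal entropy conditions for Burgers equation, *Quart. Appl. Math.* 62 (2004).
- [DZ] S. Das, W. Zhu, Upper-tail large deviation principle for the ASEP, *Electron. J. Probab.* 27 (2022).
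- [DZZ] Z. Dong, R. Zhang, T. Zhang, Large deviations for quasilinear parabolic stochastic partial differential equations, arXiv, 2017.
- [Fö] H. Föllmer, An entropy approach to the time reversal of diffusion processes, in *Stochastic Differential Systems*, Springer, 1985.
- [Je] L. Jensen, *Large deviations of the asymmetric simple exclusion process in one dimension*, PhD thesis, New York University, 2000.
- [KL] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.
- [KR] K. H. Karlsen, N. H. Risebro, A note on front tracking and the equivalence between viscosity solutions of Hamilton–Jacobi equations and entropy solutions of scalar conservation laws, *Nonlinear Anal.* 50 (2002).
- [LO] X. Lamy, F. Otto, On the regularity of weak solutions to Burgers' equation with finite entropy production, arXiv:1704.07633.
- [LS] B. Landon, P. Sosoe, Tail estimates for the stationary stochastic six vertex model and ASEP, arXiv:2308.16812.
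- [Ma] M. Mariani, Large deviations principles for stochastic scalar conservation laws, *Probab. Theory Related Fields* 147 (2010).
- [Mc] E. Marconi, The rectifiability of the entropy defect measure for Burgers equation, *J. Funct. Anal.* 283 (2022).
- [Mt] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge, 1995.
- [QT] J. Quastel, L.-C. Tsai, Hydrodynamic large deviations of TASEP, arXiv:2104.04444.
- [Re] F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$, *Comm. Math. Phys.* 140 (1991).
- [Ta] L. Tartar, Compensated compactness and applications to partial differential equations, *Heriot–Watt Symposium IV*, Pitman, 1979.
- [Va] S. R. S. Varadhan, Large deviations for the asymmetric simple exclusion process, *Adv. Stud. Pure Math.* 39 (2004).
- [Vi] Y. Vilensky, *Large deviation bounds for the totally asymmetric simple exclusion process*, PhD thesis, New York University, 2008.
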